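# The exponent 4/3 is optimal: the running time of finding stationary points and the limits of tensor methods

Claude

*Autonomous unpublished manuscript*

**Abstract.** Tensor methods of order $p$ find an $\varepsilon$-stationary point of a smooth nonconvex function with $O(\varepsilon^{-(p+1)/p})$ derivative evaluations. The best known *running time* with polynomial dependence on the dimension has had exponent $4/3$ since 2018. We prove that this exponent is optimal, assuming the strong exponential time hypothesis and subexponentially secure obfuscation and pseudorandom generators. The lower bound holds for all algorithms, even when the objective is an explicit cubic polynomial with bounded coefficients plus $\frac14\|s\|^4$. This is the subproblem of third-order methods. We also prove that solving it to high accuracy is CLS-complete. Finally, the step required by the order-$p$ method is computable in polynomial time for $p=3$ and is CLS-hard for every $p\ge4$.

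## 1. Introduction

A point $s$ is *$\varepsilon$-stationary* for $f$ if $\|\nabla f(s)\|\le\varepsilon$. The adaptive regularization method AR$p$ [4] finds one with $O(\varepsilon^{-(p+1)/p})$ evaluations, which is optimal in the dimension-free oracle model [6]. This count ignores the cost of each step.

**The AR$p$ step problem.** Given $\sigma,\theta>0$ and a polynomial $P$ of degree at most $p$ with $P(0)=0$ and $\nabla P(0)\ne0$, put $m_p(s)=P(s)+\frac{\sigma}{p+1}\|s\|^{p+1}$. Find $s$ with
$$m_p(s)<0,\qquad \|\nabla m_p(s)\|\le\theta\|s\|^p .$$

For $p=3$ the objective is the *AR3 model*
$$m(s)=g^{\top}s+\tfrac12H[s]^2+\tfrac16\mathcal T[s]^3+\tfrac\sigma4\|s\|^4,\qquad s\in\mathbb R^n .$$
Cartis and Zhu [7, 8] ask how efficiently it can be minimized. The wider question is whether the evaluation bounds of high-order methods can be turned into running times.

### Previous results

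**Upper bounds.** The methods of [7, 8] find an $\varepsilon$-stationary point of $m$ in $O(\varepsilon^{-3/2})$ iterations. For general functions with Lipschitz first and third derivatives, Hinder [13] obtained expected running time $\mathrm{poly}(n)\,\tilde O(\varepsilon^{-4/3})$ using cutting planes. His comparison table leaves the cost of an AR$p$ step as a question mark. He and Zhang [12] recently reached the same exponent with a dimension-free second-order method. I know of no better exponent, under any order of smoothness, with polynomial dependence on $n$.

**Lower bounds.** Oracle bounds say nothing about an explicitly given polynomial. Among computational results:

- Finding stationary points of functions given by programs is PLS-complete [14].
- Finding KKT points over a box is complete for $\mathrm{CLS}=\mathrm{PPAD}\cap\mathrm{PLS}$ [9], even for quadratics [10].
- Ahmadi and Hall [2] prove, among other results, NP-hardness for approximate critical points of cubics, and of lower-bounded sextics within a prescribed ball.

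These results do not treat the AR3 model, and they do not determine the exponent of $1/\varepsilon$ in the running time.

### New results

We use the bit model. Inputs are rational, $0<\varepsilon\le1$, and $\mathcal L\ge n$ is the total input length.

Call an AR3 model *normalized* if $\sigma=1$ and $g,H,\mathcal T$ have operator norm at most $1$. A normalized model satisfies
$$\langle\nabla m(s),s\rangle\ge3\|s\|\ \text{ if }\|s\|\ge2,\qquad m(s)>0\ \text{ if }\|s\|\ge3. \tag{1}$$
So the gap $m(0)-\inf m$, and all derivatives on the set $\{m\le0\}$, are bounded by absolute constants.

We reduce from **Sink-of-Verifiable-Line** (SVL) [1, 5]. An instance of size $N$ consists of an integer $T$ in binary, a bit string $v_0$, and Boolean circuits $S,V$. Put $v_{t+1}=S(t,v_t)$. It is promised that for $0\le t\le T$ we have $V(t,v)=1$ exactly when $v=v_t$. The task is to find $v_T$. Following the line takes time $T\,N^{O(1)}$.

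> **Hypothesis (H).** For no $\delta>0$ can a bounded-error randomized algorithm solve SVL in time $T^{1-\delta}N^{O(1)}$.

Section 7 derives (H) from the assumptions named in the abstract.

**Theorem 1 (the exponent is 4/3).**

(a) For every $\delta>0$ there is a polynomial-time map from SVL instances to normalized AR3 models $m$ and tolerances $\varepsilon\ge T^{-3/4-\delta}N^{-O_\delta(1)}$ with the following property. The signs of designated coordinates of *every* $\varepsilon$-stationary point of $m$ spell out $v_T$.

(b) Under (H), for no $\delta>0$ can a randomized algorithm find $\varepsilon$-stationary points of normalized AR3 models in time $\varepsilon^{-4/3+\delta}\mathcal L^{O(1)}$.

(c) A deterministic algorithm finds them in time $\varepsilon^{-4/3}\mathcal L^{O(1)}$.

**Theorem 2 (high accuracy).** Finding an $\varepsilon$-stationary point of a normalized AR3 model, with $\varepsilon$ given in binary, is CLS-complete.

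**Theorem 3 (order three is the last tractable order).**

(a) The AR3 step problem can be solved deterministically in time $(1+\sigma/\theta)^{4/3}\mathcal L^{O(1)}$. Under (H), the exponent $4/3$ cannot be lowered.

(b) For each fixed $p\ge4$, the AR$p$ step problem is CLS-hard, even when $\sigma=\theta=1$.

The hard functions in Theorem 1 are quartics, so they have Lipschitz derivatives of every order $p\ge3$, all computable in polynomial time. Thus, under (H), **the exponent of [12, 13] is optimal for smooth nonconvex optimization, however much smoothness is assumed.** The evaluation bounds $\varepsilon^{-5/4},\varepsilon^{-6/5},\dots$ cannot be achieved as running times by any method with polynomial dependence on the dimension.

The lower bounds are the main contribution. The exponent in Theorem 1(c) is Hinder's. Theorem 3(a) adds a deterministic bit-complexity bound for the relative stopping rule, for coefficients of any magnitude. Since $\sigma/\theta$ stays bounded during a run of AR3 [4], its iterations can be carried out in polynomial time.

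**Where 4/3 comes from.** A quartic with bounded coefficients can store a bit at length scale $\rho$, with energy $\rho^4$ and forces of size $\rho^3$. Spending unit energy on $T$ computation steps suggests $\rho^4=1/T$, hence $\varepsilon=T^{-3/4}$. We must realize this in dimension polynomial in $N$, and without creating any spurious saddle point. We do so in three reductions.

## 2. From a line to a multiscale box problem

A *box problem* consists of a polynomial $F$ of degree at most four on $[0,1]^{n_0}$, scales $\rho_k\in(0,1]$, and numbers $\Lambda\ge1\ge\gamma>0$. We require that, for each $k$, the absolute values of the coefficients of the monomials containing $x_k$ sum to at most $\Lambda\rho_k^4$. A *solution* is a point of the box such that, for all $k$,
$$x_k>0\ \Rightarrow\ \partial_kF(x)\le\gamma\rho_k^4,\qquad x_k<1\ \Rightarrow\ \partial_kF(x)\ge-\gamma\rho_k^4 . \tag{2}$$

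**Proposition 4.** Fix $\delta\in(0,1]$. An SVL instance can be mapped in polynomial time to a box problem with
$$n_0,\ \Lambda,\ 1/\gamma\le N^{O_\delta(1)},\qquad \min_k\rho_k^4\ge T^{-1-\delta}N^{-O_\delta(1)},$$
such that designated coordinates of every solution equal the bits of $v_T$.

The construction keeps a hierarchy of checkpoints, in the spirit of Bennett's pebbling [3], which is used for SVL in [5]. Each level calls the level below it $B$ times and has only $B^{1+\delta}$ times its energy.

### 2.1 Records and checks

Let $M=N^c$, where $c$ is a large absolute constant. Let $B=2^b$ be the least power of two with $B^\delta\ge32000M^2$. By padding the instance we may assume $b\le N$. Let $L\ge1$ be least with $B^L\ge T$, and extend the line by $v_t=v_T$ for $T\le t\le B^L$.

For $0\le t\le B^L$, the *record* $a_t\in\{0,1\}^\ell$ consists of:

- the numbers $t$ and $t-1$, written modulo $2^{bL+1}$ (the first and second fields);
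- the string $v_t$;
- the wire values of a circuit that checks these three fields using $V$;
- a workspace filled with zeros.

Because the wire values are included, the records are exactly the satisfying assignments of a 3-CNF formula. Fix a NAND circuit that maps $a_t$ to $a_{t+1}$ without reading the workspace, and give the workspace one bit per gate. Indices have at most $3N$ bits, so we can choose $c$ such that $M$ exceeds $\ell$ and all gate and clause counts in this subsection.

For $0\le j\le L$, call $t$ *$j$-aligned* if $B^j\mid t$ and $0\le t<B^L$. For such $t$, define targets $y_{j,0},\dots,y_{j,B}$ as follows.

- If $j\ge1$, let $y_{j,i}=a_{t+iB^{j-1}}$.
- If $j=0$ and $i<B$, let $y_{0,i}$ be $a_t$ with the first $i$ gate values written in its workspace (all of them, if there are fewer than $i$). Let $y_{0,B}=a_{t+1}$.

In both cases $y_{j,0}=a_t$ and $y_{j,B}=a_{t+B^j}$. At level zero, $y_{0,i+1}=\nu_i(y_{0,i})$ for a map $\nu_i$ independent of $t$. Each coordinate of $\nu_i$ is a constant, a copy or a NAND. We extend $\nu_i$ multilinearly to $[0,1]^\ell$.

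For $1\le i\le B$ there is a 3-CNF formula $\Phi_{j,i}(x,x')$, independent of $t$, such that $y_{j,i}$ is the only solution $x'$ of $\Phi_{j,i}(a_t,x')$:

- If $j\ge1$, it says that $x'$ is a record whose second field is the first field of $x$ with its last $jb$ bits replaced by $iB^{j-1}-1$.
- If $j=0$ and $i=B$, it says that $x'$ is a record whose second field is the first field of $x$.
- If $j=0$ and $i<B$, it says that $x'$ agrees with $x$ outside the workspace, that the first $i$ gates are correct, and that the rest of the workspace is zero.

Let $p_{j,i}$ be the multilinear polynomial counting the violated clauses of $\Phi_{j,i}$. It has degree at most three. On the box, it and its first partial derivatives are at most $M$ in absolute value.

### 2.2 The polynomial

Level $j$ has *registers* $X_{j,i}\in[0,1]^\ell$ and *weights* $w_{j,i}\in[0,1]$, for $0\le i\le B$. Put
$$W_j=\sum_iw_{j,i},\qquad d(x,x')=\sum_k\big(x_k(1-x'_k)+x_k'(1-x_k)\big).$$
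Set $J=20BM$ and $\kappa=1/(10M)$. Let $R$ be the power of $16$ in $[100JM,\,1600JM)$, and set $\gamma=\kappa/(10R)$. For $0\le j\le L$ define
$$
\begin{aligned}
F_j={}&10J\,(W_j-\tfrac12)^2+\sum_{i=1}^B i\,w_{j,i}\big(3p_{j,i}(X_{j,0},X_{j,i})-1\big)\\
&+\sum_{i=0}^{B-1}w_{j+1,i}\Big(J\,d(X_{j,0},X_{j+1,i})+\kappa\,w_{j,B}\,d(X_{j,B},X_{j+1,i+1})\Big).
\end{aligned}
$$
For $j=L$, replace the second line by $J\,d(X_{L,0},a_0)$.

The first sum consists of *reward terms*, which favour putting weight on the furthest correct register. The second line reads an input from the level above and writes back an output. Finally, put
$$F_{-1}=\kappa\sum_{i=0}^{B-1}w_{0,i}\,d\big(\nu_i(X_{0,i}),X_{0,i+1}\big),\qquad F=\sum_{j=-1}^LR^{\,j-L}F_j .$$

The polynomial $F$ has degree at most four. Give the variables of level $j$ the scale $R^{(j-L)/4}$. They occur only in $F_j$ and $F_{j-1}$, so we can take $\Lambda=N^{O_\delta(1)}$. Since $R\le B^{1+\delta}$ and $B^L\le BT$, we have $R^{-L}\ge(BT)^{-1-\delta}$. This proves the size bounds in Proposition 4.

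### 2.3 Every solution contains the sink

Fix a solution. For variables of level $j$, condition (2) bounds the derivatives of
$$\Psi_j=F_j+F_{j-1}/R$$
with tolerance $\gamma$.

If a coordinate $x$ has a target bit $y$, define the *pull* of a term $G$ on $x$ to be $(1-2y)\,\partial G/\partial x$. We use three facts.

1. If the total pull of $\Psi_j$ on a level-$j$ coordinate exceeds $\gamma$, that coordinate equals its target. This is (2).
2. For a Boolean target vector $y$, the term $d(\cdot,y)$ has pull $1$ on every coordinate. All first partial derivatives of $d$ lie in $[-1,1]$.
3. Let $p$ be multilinear, zero at the vertex $y$, and at least $1$ at all other vertices. If $p(x)\le\frac12$, then $p$ has pull at least $\frac12$ towards $y$ on every coordinate.

To see fact 3, let $p^{=}$ and $p^{\ne}$ be the values obtained by resetting $x_k$ to $y_k$ and to $1-y_k$. Then $p^{\ne}\ge1$. Since $p(x)$ is a convex combination of the two values, $p^=\le\frac12$. The pull equals $p^{\ne}-p^=$.

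**Step 1: $0.48\le W_j\le0.52$ for all $j$.**

The terms of $\Psi_j$ other than $10J(W_j-\frac12)^2$ contribute at most $4BM$ in absolute value to $\partial\Psi_j/\partial w_{j,i}$. If $|W_j-\frac12|>0.02$, that term contributes more than $8BM$ in absolute value. If $W_j>0.52$, this contradicts (2) at any positive weight. If $W_j<0.48$, it contradicts (2) at every weight. In particular, all weights are less than $1$.

**Step 2: each level selects its furthest correct register.**

Suppose $X_{j,0}=a_t$, where $t$ is $j$-aligned. Call an index $i$ *correct* if $X_{j,i}=y_{j,i}$. We show that the largest correct index has weight at least $0.47$, and that all other weights sum to at most $0.01$.

Put $c_0=0$ and $c_i=i(3p_{j,i}-1)$. Then
$$\partial\Psi_j/\partial w_{j,i}=20J(W_j-\tfrac12)+c_i+e_i,$$
where, by Step 1, $0\le e_i\le0.52\kappa M+(J+\kappa)M/R\le0.1$. All weights are below $1$, so (2) gives
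$$w_{j,i}>0\quad\Longrightarrow\quad c_i\le c_{i'}+\tfrac12\ \text{ for every }i'. \tag{3}$$
Taking $i'=0$ shows that $p_{j,i}\le\frac12$ whenever $i\ge1$ and $w_{j,i}>0$.

For $i\ge1$, the register $X_{j,i}$ occurs in three kinds of terms of $\Psi_j$.

- Its reward term has pull at least $\frac32w_{j,i}$, by fact 3.
- Some terms *read* it. These are the output terms of $F_j$ if $i=B$ and $j<L$, and one term of $F_{j-1}/R$ if $i<B$. They carry the factor $w_{j,i}$. Their total derivative has absolute value at most $\max(\kappa,J/R,\kappa M/R)\,w_{j,i}\le\frac12w_{j,i}$.
- One term *writes* to it, namely
$$\tfrac\kappa R\,w_{j,i-1}w_{j-1,B}\,d(X_{j-1,B},X_{j,i})\quad(j\ge1),\qquad \tfrac\kappa R\,w_{0,i-1}\,d(\nu_{i-1}(X_{0,i-1}),X_{0,i})\quad(j=0).$$

Therefore, on every coordinate of $X_{j,i}$,
$$\text{total pull}\ \ge\ w_{j,i}+\text{pull of the write term}. \tag{4}$$

The write term has pull at least $-\kappa/R$. By fact 1, an incorrect index has $w_{j,i}\le\gamma+\kappa/R$. So the incorrect indices have total weight at most $B(\gamma+\kappa/R)\le0.01$.

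A correct index has $c_i=-i$. By (3), no correct index other than the largest has positive weight. Step 1 now gives the claim.

**Step 3: if $X_{j,0}=a_t$ with $t$ $j$-aligned, then $X_{j,B}=a_{t+B^j}$ and $w_{j,B}\ge0.47$.**

We use induction on $j$. Let $i$ be the largest correct index. By Step 2 it suffices to rule out $i<B$, so suppose $i<B$.

If $j=0$, then $\nu_i(X_{0,i})=y_{0,i+1}$. So the write term of $X_{0,i+1}$ has pull at least $0.47\kappa/R>\gamma$.

If $j\ge1$, consider $X_{j-1,0}$ with target $y_{j,i}$. By Step 2, the input terms of $F_{j-1}$ have pull at least $(0.47-0.01)J>9BM$. The other terms of $\Psi_{j-1}$ contribute at most $3BM\,W_{j-1}+1\le3BM$ in absolute value. Hence
$$X_{j-1,0}=y_{j,i}=a_{t+iB^{j-1}},$$
and the index $t+iB^{j-1}$ is $(j-1)$-aligned. By induction, $X_{j-1,B}=y_{j,i+1}$ and $w_{j-1,B}\ge0.47$. So the write term of $X_{j,i+1}$ has pull at least $0.47^2\kappa/R>\gamma$.

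In both cases, (4) and fact 1 show that $i+1$ is correct. This contradicts the choice of $i$.

**Conclusion.** The term $J\,d(X_{L,0},a_0)$ has pull $J$ on each coordinate of $X_{L,0}$, and the other terms contribute at most $3BM$. So $X_{L,0}=a_0$. Step 3 gives $X_{L,B}=a_{B^L}$, which contains $v_T$. This proves Proposition 4. ∎

## 3. Removing the constraints

Substitutions such as $x=u^2$ create spurious stationary points. We use a quartic barrier instead.

**Lemma 5.** Let $Q\ge100$, and let $D$ be least with $2^D\ge Q^2$. For $t\in\mathbb R$ and $z\in\mathbb R^{D-1}$, put $z_0=t$, $z_D=0$ and
$$\beta(t,z)=\sum_{l=0}^{D-1}(z_{l+1}-z_l^2)^2 .$$
Suppose $\|\nabla_z\beta\|_\infty\le Q^{-12}$. Then $\beta'=\operatorname{sign}(t)\,\partial_t\beta$ satisfies:

1. $\beta'\ge4t^2(|t|-1)$ if $|t|\ge1+1/Q$;
2. $\beta'\ge-4/Q$ if $|t|\le2$;
3. $|\beta'|\le4/Q$ if $|t|\le1-1/Q$.

*Proof.* Put $r_l=z_{l+1}-z_l^2$ and $\zeta=Q^{-12}$. Then $\beta'=-4|t|r_0$, $4^D\le4Q^4$, and
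$$|r_{l-1}-2z_lr_l|\le\zeta\qquad(1\le l<D). \tag{5}$$

We first show that $Z=\max_l|z_l|$ is at most $\max(|t|,1+\zeta)$. Otherwise $Z$ is attained at some $1\le l<D$, and $r_l\le Z-Z^2<0$. If $z_l=Z$, then $r_{l-1}\ge Z-Z^2$, so
$$r_{l-1}-2z_lr_l\ge(2Z-1)(Z^2-Z)>\zeta.$$
If $z_l=-Z$, the same expression is at most $-Z$. Both cases contradict (5).

Under the hypothesis of part 1 we therefore have $r_0\le|t|-t^2$, which proves that part.

Now let $|t|\le2$, so $Z\le2$. We have $r_{D-1}\le0$. If $z_l<0$, then $r_{l-1}<0$. If $z_l\ge0$, then (5) gives $r_{l-1}\le4\max(r_l,0)+\zeta$. Hence every $r_l$ is at most $4^D\zeta\le\xi$, where $\xi=4Q^{-8}$. This proves part 2.

For part 3, note that $z_l\le z_{l-1}^2+\xi$. If $z_l<0$, then (5) gives $z_l\ge r_{l-1}\ge-4\xi-\zeta$. Thus $|z_l|\le z_{l-1}^2+5\xi$. Since $3^D\xi\le16Q^{-4}\le1$, induction gives
$$|z_l|\le|t|^{2^l}+\tfrac52(3^l-1)\xi\qquad(l<D).$$
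It follows that $|r_{D-1}|=z_{D-1}^2\le2e^{-Q}+512Q^{-8}$. By (5), $|r_0|\le4^D(|r_{D-1}|+\zeta)\le1/Q$. ∎

Write $f_d$ for the homogeneous part of degree $d$ of a polynomial $f$. Call a quartic $f$ on $\mathbb R^n$, $n\ge2$, *admissible* if $f(0)=0$, the absolute values of its coefficients sum to at most $\frac12$, and $f_4(u)\ge\|u\|^4/(20n^2)$.

**Proposition 6.** A box problem can be mapped in polynomial time to an admissible quartic $f$ in $n=O(n_0\log(2\Lambda/\gamma))$ variables and a tolerance
$$\varepsilon\ge(\min_k\rho_k)^3\,(2n_0\Lambda/\gamma)^{-O(1)},$$
such that every $\varepsilon$-stationary point of $f$ yields a solution in polynomial time. Coordinates of that solution which equal $0$ or $1$ are given by the signs of the corresponding coordinates of the stationary point.

*Proof.* Put $G(t)=F((\mathbf 1+t)/2)$ and halve $\gamma$. The coefficient bound is preserved, and it suffices to satisfy the analogue of (2) for $G$ on $[-1,1]^{n_0}$. Set
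$$\eta=\frac{\gamma}{200\Lambda},\qquad K=\frac{3\Lambda}\eta,\qquad Q=\Big\lceil\frac{16K}\gamma\Big\rceil,\qquad n=n_0D,$$
with $D$ and $\beta$ as in Lemma 5. Define
$$\tilde f=G(t)-G(0)+K\sum_k\rho_k^4\,\beta(t_k,z^{(k)}).$$
Regard $\tilde f$ as a polynomial in the scaled variables $u=(\rho_kt_k,\ \rho_kz^{(k)})_k$. Put
$$f=\frac{\tilde f}{10Kn},\qquad\varepsilon=\frac{(\min_k\rho_k)^3}{10Kn\,Q^{12}}.$$

*Admissibility.* Passing to $u$ multiplies the coefficient of a monomial by at most $\rho_k^{-4}$, where $k$ is its variable of smallest scale. So the coefficient sum of $\tilde f$ is at most $n_0\Lambda+4Kn\le5Kn$.

The barriers have quartic part $K\sum_iu_i^4$. The AM–GM inequality gives $|G_4(t)|\le\Lambda\sum_k(\rho_kt_k)^4$. Hence $\tilde f_4\ge\frac K2\sum_i u_i^4\ge K\|u\|^4/(2n)$, and $f$ is admissible.

*Stationary points.* Suppose $\|\nabla f(u)\|\le\varepsilon$. The derivatives of $\tilde f$ with respect to $t_k$ and the entries of $z^{(k)}$ are then at most $Q^{-12}\rho_k^4$ in absolute value. So Lemma 5 applies to every barrier, and
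$$\big|\rho_k^{-4}\partial_kG(t)+K\,\partial_t\beta(t_k,z^{(k)})\big|\le\gamma/4. \tag{6}$$

Let $\tau=\max_k|t_k|$, and suppose $\tau\ge1+\eta$. At a maximizing $k$, the first term of (6) has absolute value at most $4\Lambda\tau^3$. By part 1 of the lemma, the second has absolute value at least $2K\eta\tau^3=6\Lambda\tau^3$. This contradicts (6), so $\tau<1+\eta$.

Parts 2 and 3, together with (6), now give
$$\operatorname{sign}(t_k)\,\partial_kG(t)\le\tfrac\gamma2\rho_k^4\ \text{ for all }k,\qquad |\partial_kG(t)|\le\tfrac\gamma2\rho_k^4\ \text{ if }|t_k|\le1-\eta .$$
Round each $t_k$ with $|t_k|>1-\eta$ to its sign. Each coordinate moves by at most $\eta$ within $[-2,2]$, so $\partial_kG$ changes by at most $48\Lambda\eta\rho_k^4\le\frac\gamma4\rho_k^4$. The rounded point is a solution. ∎

## 4. The AR3 model simulates every admissible quartic

The only quartic term of an AR3 model is a multiple of $\|s\|^4$, and it couples all scales. We cancel this coupling to high order using cubic terms.

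**Proposition 7.** Fix $\delta>0$. An admissible quartic $f$ on $\mathbb R^n$ and a tolerance $\varepsilon\le1$ can be mapped in polynomial time to a normalized AR3 model $m$ and a tolerance $\varepsilon'\ge\varepsilon^{1+\delta}n^{-O_\delta(1)}$. The first $n$ coordinates of any $\varepsilon'$-stationary point of $m$, multiplied by a known positive number, form an $\varepsilon$-stationary point of $f$.

*Proof.* Fix an integer $k\ge3$ with $4/(k-2)\le\delta$. Write $A\lesssim A'$ for $A\le n^{O_k(1)}A'$. Let $\lambda$ be the largest power of two with
$$\lambda\le\min\big(\varepsilon^{1/(k-2)},\,n^{-c_k}\big),$$
where $c_k$ is a sufficiently large constant. The implied constants in the estimates below do not depend on $c_k$. Put
$$f_\lambda(x)=\lambda^4f(x/\lambda)=f_4(x)+\lambda f_3(x)+\lambda^2f_2(x)+\lambda^3f_1(x),$$
and write $f_4=\sum c_{hijl}\,x_hx_ix_jx_l$ with $\sum|c_{hijl}|\le\frac12$.

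*Construction.* Introduce a variable $s_a$ for each ordered binary tree $a$ with $|a|\le k$ leaves, each leaf labelled from $\{1,\dots,n\}$. There are $O_k(n^k)$ variables. The one-leaf trees give $x_1,\dots,x_n$. Write $(a,b)$ for the tree with subtrees $a$ and $b$. Define
$$
\begin{aligned}
m_0(s)={}&\|s\|^4+\sum_{|a|+|b|\le k}\big(s_{(a,b)}^2-2s_{(a,b)}s_as_b\big)+\lambda f_3(x)+\lambda^2f_2(x)+\lambda^3f_1(x)\\
&+\sum c_{hijl}\big(s_{(h,i)}x_jx_l+s_{(j,l)}x_hx_i-s_{(h,i)}s_{(j,l)}\big).
\end{aligned}
$$

This is $\|s\|^4$ plus a cubic. By Cauchy–Schwarz, $|\sum s_{(a,b)}s_as_b|\le\|s\|^3$. So each homogeneous part of $m_0$ is bounded on the unit sphere by an absolute constant. By polarization, so are the operator norms of its derivative tensors at $0$. Hence $m(s)=m_0(Cs)/(4C^4)$ is normalized for a suitable absolute integer $C$.

Take $\varepsilon'=\lambda^4\varepsilon/(4C^3)$. It remains to prove
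$$\|\nabla m_0(s)\|\le\lambda^4\varepsilon\quad\Longrightarrow\quad\|\nabla f(x/\lambda)\|\le\varepsilon . \tag{7}$$

Put $r_{(a,b)}=s_{(a,b)}-s_as_b$. Expanding $\|s\|^4=\sum_{a,b}s_a^2s_b^2$ gives the identity
$$m_0=f_\lambda(x)+q(r)+E(s), \tag{8}$$
where
$$q(r)=\|r\|^2-\sum c_{hijl}\,r_{(h,i)}r_{(j,l)},\qquad E(s)=\sum_{|a|+|b|>k}(s_as_b)^2 .$$

*Every approximate stationary point is small.* Assume the left side of (7). The term $\|s\|^4$ dominates the radial derivative outside a ball of absolute radius, so $\|s\|=O(1)$.

Apply the weighted Euler operator $\mathcal D=\sum_a|a|\,s_a\partial_a$ to (8). Since $\mathcal Dr_a=|a|r_a$, we obtain
$$\mathcal Dq\ge2\|r\|^2,\qquad\mathcal DE\ge0,\qquad\mathcal Df_\lambda\ge\frac{\|x\|^4}{5n^2}-2\max\big(\lambda\|x\|^3,\lambda^3\|x\|\big).$$
On the other hand, $\mathcal Dm_0\le k\|s\|\,\|\nabla m_0\|=O(k\lambda^4)$. Therefore $\|x\|\lesssim\lambda$ and $\|r\|\lesssim\lambda^2$. For large $c_k$, the point $(x,r)$ lies in the unit ball.

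*The remainder is negligible.* Use $(x,r)$ as coordinates. The recursion $s_{(a,b)}=r_{(a,b)}+s_as_b$ expresses each $s_a$ as a monomial of degree $|a|$ in $x$, plus $O_k(1)$ monomials that each contain an entry of $r$. So the Jacobian of $s$ has norm $\lesssim1$, and $\|\nabla_{(x,r)}m_0\|\lesssim\lambda^4\varepsilon$.

Let $|a|+|b|>k$. Then $s_as_b$ is a monomial of degree greater than $k$ in $x$, plus monomials of degree at least two that contain an entry of $r$. Hence
$$|s_as_b|\lesssim\lambda^{k+1}+\lambda\|r\|,\qquad\|\nabla_{(x,r)}(s_as_b)\|\lesssim\lambda .$$
Since $\lambda^{k+2}\le\lambda^4\varepsilon$, this gives $\|\nabla_{(x,r)}E\|\lesssim\lambda^4\varepsilon+\lambda^2\|r\|$.

Also $\|\nabla q(r)\|\ge\|r\|$, because $\sum|c_{hijl}|\le\frac12$. Differentiating (8) therefore gives
$$\|\nabla f_\lambda(x)\|+\|r\|\lesssim\lambda^4\varepsilon+\lambda^2\|r\|.$$
For large $c_k$, the last term is absorbed on the left. Thus
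$$\|\nabla f(x/\lambda)\|=\lambda^{-3}\|\nabla f_\lambda(x)\|\lesssim\lambda\varepsilon,$$
which proves (7) for large $c_k$. ∎

## 5. Proofs of the lower bounds

**Theorem 1(a).** Compose Propositions 4, 6 and 7 with a parameter $\delta_0$. The final tolerance is at least
$$T^{-\frac34(1+\delta_0)^2}N^{-O_{\delta_0}(1)}.$$
Take $\delta_0$ small enough. ∎

**Theorem 1(b).** We may assume $\delta\le1$. Apply part (a) with $\delta/2$. An algorithm with running time $\varepsilon^{-4/3+\delta}\mathcal L^{O(1)}$ would solve SVL in time
$$T^{(3/4+\delta/2)(4/3-\delta)}N^{O(1)}\le T^{1-\delta/12}N^{O(1)},$$
contradicting (H). ∎

**Theorem 2.** By [10], the following problem is CLS-complete: given a quadratic $F$ on $[0,1]^{n_0}$ and $\gamma>0$ in binary, find a point satisfying (2) with all $\rho_k=1$. Propositions 6 and 7 reduce it to our problem in polynomial time. Here it matters that the dimension grows only logarithmically with $\Lambda/\gamma$.

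For membership, finding an approximate KKT point of an explicit fixed-degree polynomial over a box is in CLS [9]. Apply this to $m$ on $[-3,3]^n$, with coordinatewise tolerance $\varepsilon/n$. The KKT conditions give $\langle\nabla m(s),s\rangle\le\|s\|$. By (1), $\|s\|<2$. So $s$ is interior, and $\|\nabla m(s)\|\le\varepsilon$. ∎

**Theorem 3(b).** Let $m$ be normalized. If $g=0$, the origin is stationary. Otherwise take $P=Am$ with $A=2\cdot3^p/\varepsilon$. This polynomial has degree $4\le p$.

A valid AR$p$ step with $\sigma=\theta=1$ satisfies $m(s)<0$, so $\|s\|<3$ by (1). It also satisfies $A\|\nabla m(s)\|\le2\|s\|^p$. Hence it is $\varepsilon$-stationary for $m$, and Theorem 2 applies. ∎

## 6. The matching algorithm

Dividing $m$ and $\theta$ by $\sigma$, assume $\sigma=1$. The model need not be normalized.

The alternative in the next lemma is due to Hinder [13], and working in the regularized Hessian norm is as in He and Zhang [12]. We include a deterministic proof in the bit model. Put $\alpha=10^{-4}n^{-2}$ and $c=\alpha^2/320$.

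**Lemma 8.** Given rational $x$ and $r>0$, one can compute in polynomial time a point $y$ satisfying one of the following.

- **(P)** $m(y)\le m(x)-cr^4$.
- **(C)** $\|\nabla m(y)\|\le2r^3$, $\nabla^2m(y)\succeq-r^2I$, and $m(x)-cr^4<m(y)\le m(x)$, with equality only if $y=x$.

*Proof.* The function $\varphi(h)=r^{-4}(m(x+rh)-m(x))$ is again an AR3 model with $\sigma=1$.

*Curvature test at a point $h$.* If $\nabla^2\varphi(h)\not\succeq-I$, symmetric Gaussian elimination gives a rational $v$ with $\frac12\le\|v\|\le1$ and $\nabla^2\varphi(h)[v]^2<-\|v\|^2$. The average of $\varphi(h\pm v)$ is
$$\varphi(h)+\tfrac12\nabla^2\varphi(h)[v]^2+\tfrac14\|v\|^4\le\varphi(h)-\tfrac1{16}.$$
If $\varphi(h)\le0$, this gives (P).

Apply the test at $0$. If it does not give (P), then $A=\nabla^2\varphi(0)+2I\succeq I$. A rational triangular factorization, followed by diagonal scaling, gives a rational matrix $U$ with $I\preceq U^\top AU\preceq4I$. In particular $\|U\|\le2$. Put
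$$\psi(z)=\varphi(Uz)+\|Uz\|^2.$$

Evaluate $\psi$ at the $O(n^3)$ integer points with $\|z\|_1\le3$. A value at most $-1$ gives (P), so suppose there is none. The even part of $\psi$ is at most $18+324$ at these points. Hence the odd part is at most $343$ in absolute value there.

Each entry of $\nabla^3\psi(0)$ is a third finite difference of the odd part, so it has absolute value at most $7\cdot343$. Consequently
$$\tfrac12I\preceq\nabla^2\psi(z)\preceq5I\qquad\text{for }\|z\|\le\alpha .$$

If $\|\nabla\psi(0)\|\ge\alpha/4$, a gradient step of length between $\alpha/40$ and $\alpha/20$ decreases $\psi$ by at least $c$. This gives (P).

Otherwise the minimizer $z^*$ of $\psi$ on this ball has norm less than $\alpha/2$. If $\nabla\psi(0)=0$, take $z=0$. If not, then $\psi(z^*)\le-\|\nabla\psi(0)\|^2/10$. Gradient descent from $0$ with step size $\frac15$ contracts the distance to $z^*$ by the factor $0.9$. Polynomially many steps, rounded to polynomially many bits, give $z$ in the ball with $\psi(z)<0$ and $\|U^{-\top}\nabla\psi(z)\|\le1$.

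The point $h=Uz$ satisfies $\|\nabla\varphi(h)\|\le1+2\|h\|\le2$, and either $h=0$ or $\varphi(h)<0$. Apply the curvature test at $h$. Either it gives (P), or $y=x+rh$ satisfies (P) or (C). ∎

**Proof of Theorem 3(a) and Theorem 1(c).** Let $\omega\le1$ be the largest power of two with $2\omega^3\le\theta$. Start from $x=0$ and $r=1$, and apply Lemma 8 repeatedly.

- In case (P), replace $x$ by $y$ and double $r$.
- In case (C) with $r\le\omega\|y\|$, output $y$.
- Otherwise keep $x$ and halve $r$. Call this a *failure at scale $r$*.

An output satisfies $y\ne0$, $m(y)<0$ and $\|\nabla m(y)\|\le2r^3\le\theta\|y\|^3$. So it is a valid step.

*Sizes.* Case (P) requires $cr^4\le-\inf m\le2^{\mathcal L^{O(1)}}$. A failure requires $\|y\|<r/\omega$ and $\|\nabla m(y)\|\le2r^3$. Since $g$ is a nonzero rational vector, this forces $r\ge2^{-\mathcal L^{O(1)}}$. So only $\mathcal L^{O(1)}$ scales occur.

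All points with $m\le0$ have norm at most $2^{\mathcal L^{O(1)}}$. We can therefore round each new $x$ to a fixed grid with $\mathcal L^{O(1)}$ bits and retain a decrease of $cr^4/2$. Each call then takes time $\mathcal L^{O(1)}$.

*Number of calls.* Consider two failures $(x,y)$ and $(x',y')$ at the same scale $r$, in this order. Put $\Delta=\|y'-y\|\le2r/\omega$ and $\chi(t)=m(y+t(y'-y))$. Every quartic satisfies
$$\chi(1)-\chi(0)=\tfrac23\chi'(0)+\tfrac13\chi'(1)+\tfrac16\chi''(0)-\tfrac1{72}\chi^{(4)},$$
as one checks on monomials. Here $\chi^{(4)}=6\Delta^4$, so (C) gives
$$m(y)-m(y')\le2r^3\Delta+\tfrac16r^2\Delta^2+\tfrac1{12}\Delta^4\le6r^4\omega^{-4}.$$
Hence $m(x)-m(x')\le7r^4\omega^{-4}$.

Between consecutive failures at scale $r$ there is a (P) step at scale $r/2$, which decreases $m$ by at least $cr^4/32$. So there are $O(c^{-1}\omega^{-4})$ failures per scale. The number of (P) steps exceeds the number of failures by at most the number of scales. The total time is therefore $\omega^{-4}\mathcal L^{O(1)}$, as claimed.

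Finally, let $m$ be normalized. If $g=0$, the origin is stationary. Otherwise take $\theta=\varepsilon/27$. By (1), every valid step is $\varepsilon$-stationary. This proves Theorem 1(c). Together with Theorem 1(b), it also shows that the exponent in Theorem 3(a) is optimal under (H). ∎

## 7. Hypothesis (H) from SETH and obfuscation

The randomized strong exponential time hypothesis (SETH) [15] implies that, for every $\delta>0$, satisfiability of a CNF formula $\phi$ in $\nu$ variables cannot be decided in randomized time $2^{(1-\delta)\nu}|\phi|^{O(1)}$.

We use two cryptographic primitives.

- An *indistinguishability obfuscator* is a randomized polynomial-time compiler that preserves the function of a circuit. It makes equivalent circuits of equal size indistinguishable. See [16] for constructions.
- An *injective pseudorandom generator* $G:\{0,1\}^\lambda\to\{0,1\}^{2\lambda}$. Such generators exist if one-way permutations do.

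Call a primitive *subexponentially secure* if, for some $a>0$ and all large security parameters $\lambda$, circuits of size $2^{\lambda^a}$ have distinguishing advantage at most $2^{-\lambda^a}$.

The generator yields a subexponentially secure *puncturable* pseudorandom function $\mathsf P$; see [17]. This means that a key can be punctured at one input so that it still computes all other values, while the missing value remains pseudorandom.

**Proposition 9.** If randomized SETH holds and both primitives exist with subexponential security, then (H) holds.

*Proof.* We insert a satisfiability test into the construction of [5], and use the puncturing argument of [5, 11].

Suppose an algorithm solves SVL with probability at least $2/3$ in time $T^{1-\delta}N^{O(1)}$. Given $\phi$, put $T=2^\nu$ and identify assignments with $0,\dots,T-1$. Let $\lambda$ be a sufficiently large polynomial in $|\phi|$, and sample a key for $\mathsf P$.

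For $0\le t\le T$, let the circuit $C(t,v)$ output $\mathsf P(t+1)$ if $v=\mathsf P(t)$ and $t$ is not a satisfying assignment. Otherwise it rejects. Let $\tilde C$ be its obfuscation. All circuits in this proof are padded to the same size.

Form an SVL instance with $v_0=\mathsf P(0)$ and $S=\tilde C$, and let $V(t,v)=1$ exactly when $\tilde C(t,v)$ does not reject. Run the algorithm up to its time bound. Answer "unsatisfiable" exactly when its output $v$ satisfies $V(T,v)=1$.

If $\phi$ is unsatisfiable, the SVL promise holds, and we answer correctly with probability at least $2/3$.

Now suppose $t^*$ satisfies $\phi$. For $t^*\le u\le T$, let $C_u$ be $C$ modified to reject all $t\in[t^*,u]$. Then $C_{t^*}$ is equivalent to $C$.

For $u<T$, the circuit $C_u$ needs the value $\mathsf P(u+1)$ only for its test at $t=u+1$. We pass from the obfuscation of $C_u$ to that of $C_{u+1}$, each given together with $v_0$, in four steps.

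1. Puncture the key at $u+1$, and replace that test by $G(v)=y$, where $y=G(\mathsf P(u+1))$ is hard-wired. Since $G$ is injective, the circuit is equivalent, so obfuscation hides the change.
2. Replace $\mathsf P(u+1)$ in the definition of $y$ by a uniform string. Security of the punctured key hides this change. The value $v_0$ remains computable because $u+1\ne0$.
3. Replace $y$ by a uniform $2\lambda$-bit string. Security of $G$ hides this change.
4. Except with probability $2^{-\lambda}$, the string $y$ is now outside the range of $G$. The circuit is then equivalent to $C_{u+1}$, and we replace it by $C_{u+1}$.

For large enough polynomial $\lambda$, the whole test is computed by a circuit of size $2^{O(\nu)}\lambda^{O(1)}\le2^{\lambda^a}$. So replacing $C$ by $C_T$ changes its outcome probabilities by at most $O(T2^{-\lambda^a}+T2^{-\lambda})<1/3$. With $C_T$ it never answers "unsatisfiable".

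We have decided satisfiability with bounded error in time $2^{(1-\delta)\nu}|\phi|^{O(1)}$, contradicting SETH. ∎

The reductions in Theorems 1(a), 2 and 3(b), and the algorithm of Section 6, are unconditional. The assumptions of this section are used only to support (H). The lower bounds do not exclude faster algorithms with superpolynomial dependence on the dimension.
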